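\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\lcm}{lcm}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{conj}{Conjecture}

\begin{document}

\title[Erd\H{o}s--Selfridge curves with most factors omitted]
{Rational points on Erd\H{o}s--Selfridge curves\\ with most factors omitted}
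\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Bennett and Siksek proved that if $x$ is rational and $x(x+1)\cdots(x+k-1)$ is a
non-zero $\ell$-th power, with $\ell$ prime, then $\log\ell<3^k$. We show that it is
enough to retain any $50\pi(k)$ of the $k$ factors, and that the exponent then
satisfies $\log\ell<300k$. More generally, we prove the rational analogue of the
Schinzel--Tijdeman theorem for separable polynomials with at least fifty times as many
rational roots as bad primes. The proof uses no Frey curves.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Erd\H{o}s and Selfridge \cite{ErSe}, the equation
\begin{equation}\label{eq:ES}
x(x+1)\cdots(x+k-1)=y^\ell, \qquad k,\ell\ge 2,
\end{equation}
cannot be solved in positive integers. Sander \cite{Sa} proposed a description of its
rational solutions; in its corrected form \cite{BS1,Pr1}, this allows $y\ne0$ only when
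$\ell\le3$.

Even bounding $\ell$ is much harder for rational points than for integral ones. For
integers $x$ and $y$, the following statement is a theorem of Schinzel and Tijdeman
\cite{ST}.

\begin{conj}
Let $f\in\Q[X]$ have at least two distinct roots. If $\ell$ is sufficiently large, then
every rational solution of $f(x)=y^\ell$ has $y\in\{0,\pm1\}$.
\end{conj}

This is a consequence of the $abc$-conjecture. (The preprint \cite{H10} invokes an
announced proof of the latter; nothing here depends on it.) Bennett and Siksek
\cite{BS1} established it for equation \eqref{eq:ES}. Using Frey curves and level
lowering, they showed that $\log\ell<3^k$ whenever $\ell$ is prime and $y\neq0$. For
large $k$, Das and Pratt \cite{DP} obtained a smaller bound, still doubly exponential,
and Pratt \cite{Pr1,Pr2} treated small exponents. Xu \cite{Xu} has now proved Sander's
conjecture for all $k$ beyond an effectively computable constant.

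Much attention has also been paid to the equation
\begin{equation}\label{eq:main}
\prod_{i\in\cA}(x+i)=y^\ell, \qquad \cA\subseteq\{0,1,\dots,k-1\},
\end{equation}
in which some factors are omitted. The method of \cite{BS1} was adapted to it by Das,
Laishram and Saradha \cite{DLS} and by Edis \cite{Ed}, among others, and
\cite[Theorem~1.2]{Xu} permits the omission of any $O(k/\log k)$ factors. In this paper
we omit all \emph{but} $O(k/\log k)$ of them. As usual, $\pi(k)$ is the number of primes
up to $k$.

\begin{thm}\label{thm:main}
Let $k\ge2$, and let $\cA\subseteq\{0,1,\dots,k-1\}$ have at least $50\pi(k)$ elements.
Then only finitely many triples $(x,y,\ell)$, with $x,y\in\Q$, $y\ne0$ and $\ell\ge2$,
satisfy \eqref{eq:main}. Those for which $\ell$ is prime have
\[
\log\ell<300k.
\]
\end{thm}

The hypothesis forces $k$ to be large; the full product satisfies it for all
$k\ge10^{23}$. In that case Theorem~\ref{thm:main} removes one exponential from the
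bounds of \cite{BS1} and \cite{DP}, although it is weaker than Xu's theorem in the
range where the latter applies.

Theorem~\ref{thm:main} follows from a statement that involves no arithmetic
progressions. By an $S$-unit we mean a non-zero rational number that is a unit at every
prime outside $S$.

\begin{thm}\label{thm:general}
Let $S$ be a set of $s\ge1$ primes. Let $r_1,\dots,r_m$ be distinct integers in $[1,R]$
whose differences are $S$-units, where $m\ge50s$, and let $\ell$ be a prime with
\[
\log\ell\ge250s\log(2R).
\]
Suppose that $x\in\Q\setminus\{r_1,\dots,r_m\}$ satisfies $\ell\mid\ord_p(x-r_i)$ for
all $i$ and all primes $p\notin S$. Then every $x-r_i$ is an $S$-unit.
\end{thm}

\begin{cor}\label{cor:ST}
Let $f\in\Z[X]$ be separable with leading coefficient $a$, and let $s$ be the number of
primes dividing $2a\Disc(f)$. If $f$ has at least $50s$ rational roots, then
$f(x)=y^\ell$ has only finitely many solutions with $x,y\in\Q$, $y\notin\{0,\pm1\}$ and
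$\ell\ge2$. The prime exponents that occur are effectively bounded in terms of $f$.
\end{cor}

Our method is quite different from that of \cite{BS1}. We construct an infinite tower
of $\ell$-covers of the line over $\Q(\zeta_\ell)$, branched only at the $r_i$, in which
$\infty$ splits completely and $x$ has a rational lift at every level. An auxiliary
function on a high level of the tower then shows that $x$ cannot be as close to $\infty$
as its denominator requires. Two difficulties arise because $\ell$ is unbounded. The
first is that the class group of $\Q(\zeta_\ell)$ obstructs the lifting of $x$.
Lemma~\ref{lem:GS} allows us to use only the half of the obstruction that is controlled
by Bernoulli numbers. The second is wild ramification, which we control by making the
tower split over a large $\ell$-adic disc.

Several ingredients come from elsewhere. Towers of curves with a completely split
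rational point were studied by Frey, Kani and V\"olklein \cite{FKV}.
Lemma~\ref{lem:GS} is a variant of the inequality of Golod and Shafarevich \cite{GS};
the use of an involution in that setting goes back to Koch and Venkov \cite{KV}, and
for the device of cutting a tower by deep relations, see \cite{HMR}.
Lemma~\ref{lem:action} follows Hain and Matsumoto \cite{HM}. The argument of
Section~\ref{sec:aux} is modelled on the algebraicity criteria and degree bounds of
Andr\'e \cite{An} and Calegari, Dimitrov and Tang \cite{CDT}, and is closely related to
the theorems of Ihara \cite{Ih} and Bost \cite{Bo} on fundamental groups of arithmetic
surfaces.

\section{A Lower Bound for the Height}

We write $h$ for the absolute logarithmic height. Let $S$, $R$ and the $r_i$ be as in
Theorem~\ref{thm:general}. Write $x=a/b$ in lowest terms and put $n_i=a-r_ib$. Then
$\gcd(n_i,b)=1$, and $\gcd(n_i,n_j)$ divides $r_i-r_j$ for $i\ne j$. Our first lemma is
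a classical argument of Erd\H{o}s.

\begin{lem}\label{lem:erdos}
If at least $s+2$ of the $n_i$ are $S$-units, then $h(x)\le\log(2R^{s+1})$.
\end{lem}

\begin{proof}
For each $p\in S$, mark one of these $n_i$ with largest $p$-adic valuation. Two of
them, say $n_i$ and $n_j$, remain unmarked. Any prime power dividing either of these
divides a non-zero difference of the $r$'s, so $|n_i|,|n_j|\le R^s$. Now use
$(r_j-r_i)b=n_i-n_j$ and $(r_j-r_i)a=r_jn_i-r_in_j$.
\end{proof}

From here to the end of Section~\ref{sec:aux}, we assume that the hypotheses of
Theorem~\ref{thm:general} hold and that some $x-r_i$ is \emph{not} an $S$-unit. Keeping
that index and discarding others, we may suppose that $m=50s$. Every prime below $m$
divides some difference $r_i-r_j$, so $s\ge\pi(m)\ge m/\log m$ by \cite{RS}. Hence
$\log m\ge50$, and
\begin{equation}\label{eq:sizes}
m=50s,\qquad s>10^{19},\qquad R\ge m,\qquad \ell\ge(2R)^{5m}.
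\end{equation}
We use \eqref{eq:sizes} without comment in numerical estimates.

\begin{lem}\label{lem:lower}
We have $h(x)\ge\ell^{1.97}$.
\end{lem}

\begin{proof}
The valuations of $b$ and of the $n_i$ at primes outside $S$ are multiples of $\ell$.
By assumption there is a prime $p\notin S$, necessarily odd, such that either
$p^\ell\mid b$, in which case we put $j=1$, or $p^\ell\mid n_j$ for some $j$. Thus
$h(x)\ge\ell-\log(2R)$. By Lemma~\ref{lem:erdos}, the set $I$ of indices $i\ne j$ for
which $n_i$ is not an $S$-unit has at least $m-s-2$ elements. For $i\in I$ put
\[
c_i=\frac{n_i}{n_j}\quad\text{if }p\mid b,\qquad\qquad
c_i=\frac{n_i}{(r_j-r_i)b}\quad\text{if }p\mid n_j.
\]
In both cases $\ord_p(c_i-1)\ge\ell$ and $h(c_i)\le h(x)+\log(2R)$. The $c_i$ are
multiplicatively independent, since each involves a prime outside $S$ that occurs in no
other.

For $e\in\Z^I$ write $c^e=\prod c_i^{e_i}$. The vectors $e$ for which $c^e=u^\ell$ with
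$u\in\Q$ form a subgroup of index at most $\ell^s$. On this subgroup, reducing $u$
modulo $p$ gives a homomorphism to the $\ell$-th roots of unity in $\F_p$. Its kernel
has index at most $\ell^{s+1}$ in $\Z^I$, so by Minkowski's theorem it contains some
$e\ne0$ with
\[
\max|e_i|\le\ell^{(s+1)/(m-s-2)}\le\ell^{0.021}.
\]
The corresponding $u$ is not $1$, and
$\ord_p(u-1)=\ord_p(u^\ell-1)-\ord_p(\ell)\ge\ell-1$. Hence
$h(u)\ge(\ell-1)\log3-\log2\ge\ell$, and
\[
\ell^2\le h(c^e)\le m\,\ell^{0.021}\bigl(h(x)+\log(2R)\bigr).
\]
The lemma follows.
\end{proof}

\section{A Golod--Shafarevich Inequality in Even Weights}

Let $\Delta=(\Z/\ell\Z)^\times$, and let $\omega:\Delta\to\Z_\ell^\times$ be the
Teichm\"uller character. The part of \emph{weight} $n$ of an $\F_\ell[\Delta]$-module is
its $\omega^n$-eigenspace; taking this part is an exact functor. For a pro-$\ell$ group
$\Gamma$, we write $\Gamma_n$ for the Zassenhaus filtration: $g\in\Gamma_n$ if $g-1$
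lies in the $n$-th power of the augmentation ideal of $\F_\ell[[\Gamma]]$. Recall that
$\Gamma_2$ is the Frattini subgroup, that $\Gamma_n$ contains the $n$-th term of the
lower central series, and that $\Gamma_n/\Gamma_{n+1}$ is elementary abelian and
central in $\Gamma/\Gamma_{n+1}$. Subgroups and ideals are always taken to be closed.

\begin{lem}\label{lem:GS}
Let $\cF$ be a free pro-$\ell$ group of rank $d\ge100$ on which $\Delta$ acts, with
$\cF/\cF_2$ of weight $1$. Let $\Gamma$ be the quotient of $\cF$ by a $\Delta$-stable
normal subgroup, normally generated by a set comprising at most $\nu_n$ elements of
$\cF_n$ for each $n\ge2$. Let $H$ be a $\Delta$-stable subgroup of $\Gamma$, and let
$\eta_n$ be the dimension of the part of weight $n$ of its Frattini quotient $H/H_2$.
Put $t=2/d$ and suppose that
\[
\sum_{n\ge2}\nu_nt^n\le\frac35,\qquad \eta_1\le\frac d4,\qquad
\sum_{\substack{n\ge2\\ n\text{ even}}}\eta_nt^n<1.
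\]
Then $H$ has infinite index in $\Gamma$.
\end{lem}

Note that nothing is assumed about $\eta_3,\eta_5,\dots$.

\begin{proof}
Let $\Lambda=\F_\ell[[\cF]]$, with augmentation ideal $I$. Choose $u_1,\dots,u_d\in I$
of weight $1$ lifting a basis of $I/I^2$. Then $\Lambda$ is the ring of non-commutative
power series in the $u_i$, so $I=\bigoplus u_i\Lambda$ and $I^n/I^{n+1}$ has weight $n$.

Let $\fn$ be the kernel of $\Lambda\to\F_\ell[[\Gamma]]$. We first choose generators of
$\fn$ that are eigenvectors. Filter $Y=\fn/(I\fn+\fn I)$ by the images $Y_j$ of
$\fn\cap I^j$. Then $\dim Y/Y_{j+1}\le\nu_2+\dots+\nu_j$, and $Y_j/Y_{j+1}$ has weight
$j$. Lift a basis of each $Y_j/Y_{j+1}$ to elements of weight $j$ in $\fn\cap I^j$. By
Nakayama's lemma these elements generate $\fn$ as a two-sided ideal. We replace $\nu_j$
by $\dim Y_j/Y_{j+1}$; by partial summation, this does not increase $\sum\nu_jt^j$.

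Suppose that $H$ has finite index, and write $V=\F_\ell[\Gamma/H]=\Lambda/J$. The left
ideal $J/\fn$ is generated by the augmentation ideal of $H$, so $J/(IJ+\fn)$ is a
quotient of the $\Delta$-module $H/H_2$. Since $IJ=\bigoplus u_iJ$, there is for each
$n\ge1$ an exact sequence of $\Delta$-modules
\[
0\longrightarrow\frac{J+I^{n+1}}{IJ+I^{n+1}}\longrightarrow
\bigoplus_{i=1}^du_i\,(V/I^nV)\longrightarrow IV/I^{n+1}V\longrightarrow0.
\]
The image of $\fn$ in the first term is spanned by the products $\beta\lambda$, where
$\beta$ is one of our generators and $\lambda\in\Lambda$. If $\beta\in I^j$, the class
of $\beta\lambda$ depends only on the image of $\lambda$ in $V/I^{n+1-j}V$. Let $b_n$ be
the dimension of the part of weight $n$ of $V/I^{n+1}V$, so that $b_0=1$. Taking parts
of weight $n$ in the sequence, we find that
\begin{equation}\label{eq:GS}
d\,b_{n-1}\le b_n+\sum_{j=2}^n\nu_jb_{n-j}+\eta_n\qquad(n\ge1).
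\end{equation}
Put
\[
P(X)=1-dX+\sum_{j\ge2}\nu_jX^j,\qquad Q(X)=\sum_{n\ge0}\dim(I^nV/I^{n+1}V)\,X^n.
\]
As $I^nV/I^{n+1}V$ has weight $n$, we have $\sum b_nX^n=Q(X)/(1-X^{\ell-1})$. Multiply
\eqref{eq:GS} by $t^n$ and sum over even $n\ge2$. Since $\ell-1$ is even, this gives
\begin{equation}\label{eq:even}
\frac{P(t)Q(t)+P(-t)Q(-t)}{2(1-t^{\ell-1})}\ \ge\
1-\sum_{\substack{n\ge2\\ n\text{ even}}}\eta_nt^n\ >\ 0.
\end{equation}

To compute $Q$ we may divide by an open normal subgroup contained in $H$, and so take
$\Gamma$ to be finite. By the theorem of Jennings and Quillen \cite{Qu}, the graded ring
of $\F_\ell[\Gamma]$ is the restricted enveloping algebra $\mathfrak u$ of
$\fg=\bigoplus\Gamma_n/\Gamma_{n+1}$. The images of the groups $H\cap\Gamma_n$ form a
restricted subalgebra $\fh$ of $\fg$, and the graded module of $V$ is a quotient of
$\mathfrak u/\mathfrak u\fh$. By the Poincar\'e--Birkhoff--Witt theorem the latter has
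dimension $[\Gamma:H]=\dim V$, so the two are equal, and
\[
Q(X)=\prod_{n\ge1}\bigl(1+X^n+\dots+X^{n(\ell-1)}\bigr)^{c_n},
\qquad c_n=\dim(\fg_n/\fh_n).
\]
Here $c_1\ge d-\eta_1\ge3d/4$. Each factor is positive at $X=-t$, and no larger there
than at $X=t$. For $n=1$, the value $(1+t^\ell)/(1+t)$ of the bracket at $-t$ is at most
$1$, and its value at $t$ is larger by at least $2t$. Therefore
\[
Q(t)/Q(-t)\ge(1+2t)^{c_1}\ge(1+4/d)^{3d/4}>9.
\]
Since $P(t)\le-2/5$ and $P(-t)\le18/5$, this contradicts \eqref{eq:even}.
\end{proof}

\section{A Tower of Covers of the Line}

Let $L=\Q(\zeta_\ell)$, and identify $\Gal(L/\Q)$ with $\Delta$. We use the coordinate
$T=1/X$ on the line, put $\xi=1/x$, and call $1/r_1,\dots,1/r_m$ the \emph{branch
points}. For a place $v$ of $L$, the absolute value $|\cdot|_v$ on $\C_v$ extends the
usual real or $p$-adic one on $\Q$.

Let $v$ be finite, and let $\D\subset\C_v$ be a closed disc with centre $a\in L$ and
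radius in $|\C_v^\times|_v$. We write $\cM(\D)\subset L_v((T-a))$ for the fraction field
of the ring of power series convergent on $\D$. We write $\cU(\D)$ for the group of
convergent series $u$ with $u(a)=1$ and $|u-1|_v<1$ on $\D$, and $u^{1/\ell}$ for the
formal root with constant term $1$. When $v$ is the unique place above $\ell$ and $\D$ is
the disc $|T|_v\le\ell^{-\theta}$, we abbreviate these to $\cM_\theta$ and
$\cU_\theta$; both are stable under the action of $\Delta$ on coefficients. Recall that
the binomial series for $(1+w)^{1/\ell}$ converges for $|w|_v<1$ if $v\nmid\ell$, and
for $|w|_v<\ell^{-\ell/(\ell-1)}$ if $v\mid\ell$.

\begin{prop}\label{prop:tower}
There is a Galois extension $E$ of $L(T)$, contained in $L((T))$ and with pro-$\ell$
Galois group $\Gamma$, such that
\begin{enumerate}
\item[(i)] $E/L(T)$ is unramified away from the branch points;
\item[(ii)] $E\subset\cM_\theta$, where $\theta=1.7/m$;
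\item[(iii)] the decomposition group of a place of $E$ above $T=\xi$ has infinite index
in $\Gamma$.
\end{enumerate}
\end{prop}

We require three lemmas.

\begin{lem}\label{lem:kummer}
Let $\D$ be a disc as above containing no branch point. Let
$F\subset F'\subset L((T-a))$ be finite extensions of $L(T)$, unramified away from the
branch points, with $F\subset\cM(\D)$. If $y\in F'$ is non-zero and $y^\ell\in F$, then
$y=q\,u^{1/\ell}$ with $q\in L_v(T)$ and $u\in\cU(\D)$.
\end{lem}

\begin{proof}
The order of vanishing at a point of $\D$ defines a valuation on $F$. It is either
trivial or attached to a place that is unramified in $F'$. So every zero or pole of
$y^\ell$ in $\D$ has order divisible by $\ell$. By Weierstrass preparation,
$y^\ell=c\,q_0^\ell u$ with $c\in L_v$, $q_0\in L_v(T)$ and $u\in\cU(\D)$. The Laurent
series $y/(q_0u^{1/\ell})$ has constant $\ell$-th power, and hence is constant.
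\end{proof}

Let $\widetilde L$ be the maximal pro-$\ell$ extension of $L$ unramified outside
$S\cup\{\ell\}$, and put $G=\Gal(\widetilde L/\Q)$ and $G_0=\Gal(\widetilde L/L)$. By
the Schur--Zassenhaus theorem we may fix a splitting $G=G_0\rtimes\Delta$.

\begin{lem}\label{lem:coh}
The spaces $H^1(G,\Q_\ell(1))$ and $H^1(G,\F_\ell(1))$ have dimension at most $s+1$.
Moreover,
\begin{enumerate}
\item[(i)] $\dim H^1(G,\Q_\ell(n))\le1$ for all $n\ge2$;
\item[(ii)] $\dim H^1(G,\F_\ell(n))\le s+1+n^2$ for all even $n\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
These spaces embed in the cohomology of
$\mathcal O=\Z[1/p:p\in S\cup\{\ell\}]$, and the first assertion is Kummer theory. For
$M=\Q_\ell(n)$ or $\F_\ell(n)$, we have the exact sequence
\[
0\to H^1(\Z[1/\ell],M)\to H^1(\mathcal O,M)\to
\bigoplus_{p\in S\setminus\{\ell\}}H^0(\F_p,M(-1)).
\]
The last term has dimension at most $s$, and vanishes for $M=\Q_\ell(n)$ with $n\ge2$.
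By a theorem of Soul\'e \cite{So}, for $n\ge2$ the dimension of
$H^1(\Z[1/\ell],\Q_\ell(n))$ is $1$ or $0$ according as $n$ is odd or even. This proves
(i).

For even $n\ge2$, the group $H^1(\Z[1/\ell],\Z_\ell(n))$ is finite cyclic, and the order
of $H^2(\Z[1/\ell],\Z_\ell(n))$ is the $\ell$-part of the numerator of $B_n/n$, where
$B_n$ is the Bernoulli number. This is a consequence of the theorem of Mazur and Wiles
\cite{MW}; see \cite[Chapter VI, \S8]{We}. The numerator is at most
$n!\,(n+1)!<\ell^{n^2}$. The long exact sequence for multiplication by $\ell$ now gives
$\dim H^1(\Z[1/\ell],\F_\ell(n))\le1+n^2$, which proves (ii).
\end{proof}

Let $\Omega\subset\Qbar((T))$ be the maximal pro-$\ell$ extension of $\Qbar(T)$
unramified away from the branch points. Its Galois group $\Pi$ is free pro-$\ell$ of
rank $m-1$. It is generated by inertia generators $g_1,\dots,g_m$ at the branch points,
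and its abelianization is $\Z_\ell(1)^{m-1}$. The action of $\Gal(\Qbar/\Q)$ on
coefficients gives
\[
\Gal(\Omega/\Q(T))=\Pi\rtimes\Gal(\Qbar/\Q).
\]
The points $r_1,\dots,r_m,\infty$ of the $X$-line remain distinct modulo every
$p\notin S$. By Grothendieck's specialization theorem \cite[Expos\'e XIII]{SGA}, the
action of $\Gal(\Qbar/\Q)$ on $\Pi$ is therefore unramified outside $S\cup\{\ell\}$, and
$\Pi\rtimes\pi_1(\operatorname{Spec}\mathcal O)$ is a quotient of the fundamental group
of $\mathbb P^1_{\mathcal O}\setminus\{r_1,\dots,r_m\}$. The group $\Gal(\Qbar/L)$ acts
trivially on $\Pi/\Pi_2$, and so acts on $\Pi$ through a pro-$\ell$ group. Hence the
action on $\Pi$ factors through $G$. For the resulting action of $\Delta$, the quotient
$\Pi_n/\Pi_{n+1}$ has weight $n$.

Let $N_0$ be the normal subgroup of $\Pi$ generated by the $g_i^\ell$ and by all
$\sigma(g)g^{-1}$ with $\sigma\in G_0$ and $g\in\Pi$. It is $G$-stable, since $G$ maps
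each $g_i$ to a conjugate of a power of $g_i$.

\begin{lem}\label{lem:action}
The group $N_0$ is normally generated by a set comprising at most $m(s+4)^{n-1}$
elements of $\Pi_n$ for each $n\ge2$.
\end{lem}

\begin{proof}
Let $C^n$ be the lower central series of $\Pi$, with $C^1=\Pi$. For $n\ge1$, let
$G^{(n)}$ be the subgroup of $G$ acting trivially on $\Pi/C^{n+1}$. Then $G^{(1)}$ is the
kernel of the cyclotomic character, and $G_0/G^{(1)}$ is procyclic. The map
$\sigma\mapsto(g\mapsto\sigma(g)g^{-1})$ embeds $G^{(n)}/G^{(n+1)}$ in
$\Hom(C^1/C^2,C^{n+1}/C^{n+2})$. As $\Pi$ is free, it follows that
$G^{(n)}/G^{(n+1)}\cong\Z_\ell(n)^{a_n}$ for some $a_n$.

Let $\fg$ be the Lie algebra of the nilpotent $\ell$-adic Lie group $G^{(1)}/G^{(n+1)}$.
Choose an element of $G$ whose cyclotomic character has infinite order. Its eigenspaces
define a grading of $\fg$, in which the piece of degree $j\le n$ has dimension $a_j$.
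The group $G$ acts on $\fg/[\fg,\fg]$ through the abelian group $G/G^{(1)}$, so
$\fg/[\fg,\fg]\cong\bigoplus_j\Q_\ell(j)^{a_j'}$ for some $a'_j$. The image of $G^{(1)}$
spans this space. By inflation and restriction,
\[
a_j'\le\dim\Hom_G(G^{(1)},\Q_\ell(j))=\dim H^1(G,\Q_\ell(j)).
\]
By Lemma~\ref{lem:coh}, $\fg$ is thus generated by at most $s+1$ elements of degree $1$
and at most one element of each higher degree. The number of words of degree $n$ in such
letters is at most $(s+2)^n$, by induction. Hence $a_n\le(s+2)^n$.

The image of $G_0$ in the automorphism group of $\Pi$ is therefore generated by one
element of $G_0$ together with at most $(s+2)^n$ elements of $G^{(n)}$ for each $n\ge1$.
To generate $N_0$ it suffices to take the $g_i^\ell$, and the $\sigma(g_i)g_i^{-1}$ for
these $\sigma$. All of these lie in $\Pi_2$, and those with $\sigma\in G^{(n)}$ lie in
$C^{n+1}\subset\Pi_{n+1}$.
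\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
Call a normal subgroup $N$ of $\Pi$ \emph{admissible} if it is $\Delta$-stable and
contains $N_0$. For such $N$, let $E(N)$ be the subfield of $\Omega$ fixed by $N$ and by
$\Gal(\Qbar/L)$. It lies in $L((T))$. Since $\Gal(\Qbar/L)$ acts trivially on $\Pi/N$,
the field $E(N)$ is Galois over $\Q(T)$ with group $(\Pi/N)\rtimes\Delta$, and over
$L(T)$ with group $\Pi/N$.

Each class in $\Pi_n/\Pi_{n+1}$ contains an element $g$ with
$\delta(g)=g^{\omega(\delta)^n}$ for all $\delta\in\Delta$; we call $g$ an
\emph{eigenlift}. Indeed, $\Delta$ acts on the class by
$g\mapsto\delta(g)^{\omega(\delta)^{-n}}$. If $g$ is fixed modulo $\Pi_j$, then the
action on $g\Pi_j/\Pi_{j+1}$ is affine, and has a fixed point because
$\ell\nmid\#\Delta$. We obtain an eigenlift in the limit. Adding eigenlifts to the
normal generators of an admissible subgroup gives another admissible subgroup.

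Put $\theta_n=(1.7-0.08\cdot2^{-n})/m$. We construct admissible subgroups
$N^{(2)}\subset N^{(3)}\subset\cdots$ such that
\begin{equation}\label{eq:layer}
E(N^{(n)}\Pi_n)\subset\cM_{\theta_n}.
\end{equation}

\smallskip\noindent\emph{The first layer.}
The characters of $\Pi/\Pi_2$ correspond to the series $\phi_e^{1/\ell}$, where
\[
\phi_e=\prod_{i=1}^m(1-r_iT)^{e_i},\qquad 0\le e_i<\ell,\qquad
\sum e_i\equiv0\pmod\ell.
\]
The $r_i$ are distinct modulo $\ell$, so the conditions
$\sum_ie_ir_i^j\equiv0\pmod\ell$ for $0\le j<30s$ define a space of characters of
dimension $d=20s$. For $e$ in this space, taking the logarithmic derivative shows that
$\phi_e\equiv1$ modulo $(\ell T,T^{30s})$. Since $30s\theta_2=1.008$, on the disc
$|T|_v\le\ell^{-\theta_2}$ we have
\[
|\phi_e-1|_v\le\max(\ell^{-1-\theta_2},\ell^{-1.008})<\ell^{-\ell/(\ell-1)}.
\]
Thus $\phi_e^{1/\ell}\in\cM_{\theta_2}$. Let $N_1$ be normally generated by eigenlifts of
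a basis of the annihilator of our space in $\Pi/\Pi_2$. These eigenlifts form part of a
free basis of $\Pi$, so $\cF=\Pi/N_1$ is free of rank $d$. The group $N^{(2)}=N_0N_1$
satisfies \eqref{eq:layer}.

\smallskip\noindent\emph{The higher layers.}
Suppose $N^{(n)}$ has been constructed. Put $F=E(N^{(n)}\Pi_n)$ and
$F'=E(N^{(n)}\Pi_{n+1})$. The group $Z=\Gal(F'/F)$ is a quotient of $\Pi_n/\Pi_{n+1}$,
so $Z^*=\Hom(Z,\mu_\ell)$ has weight $1-n$. For $\chi\in Z^*$, let $y_\chi\in F'$ be a
non-zero element on which $Z$ acts by $\chi$; it is unique up to $F^\times$. We obtain a
$\Delta$-equivariant homomorphism
\[
\psi:Z^*\longrightarrow L_v((T))^\times/\cM_{\theta_{n+1}}^\times,\qquad
\chi\longmapsto y_\chi,
\]
where $v\mid\ell$. By Lemma~\ref{lem:kummer}, its image is contained in the image of
$\cU_{\theta_n}$ under $u\mapsto u^{1/\ell}$.

Let $J=2/(\theta_{n+1}-\theta_n)=50\cdot2^nm$. If $u\in\cU_{\theta_n}$ and
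$u\equiv1\pmod{T^{J+1}}$, then $|u-1|_v<\ell^{-2}$ for $|T|_v\le\ell^{-\theta_{n+1}}$,
and so $u^{1/\ell}\in\cM_{\theta_{n+1}}$. Now filter $\cU_{\theta_n}$ by the order of
vanishing of $u-1$ at $0$. We see that the image of $\cU_{\theta_n}$ has a filtration
with $J$ steps, each a quotient of $\mathfrak a/\ell\mathfrak a$ for some fractional
ideal $\mathfrak a$ of $\Z_\ell[\zeta_\ell]$. Every character of $\Delta$ occurs exactly
once in $\mathfrak a/\ell\mathfrak a$, because
$(1-\zeta_\ell)^j/(1-\zeta_\ell)^{j+1}$ has weight $j$. As $Z^*$ has a single weight,
the image of $\psi$ has dimension at most $J$.

The annihilator of $\ker\psi$ in $Z$ is therefore generated by the images of at most
$J$ eigenlifts in $\Pi_n$. We add these to $N^{(n)}$ to obtain $N^{(n+1)}$. Then
$E(N^{(n+1)}\Pi_{n+1})$ is generated over $F$ by the $y_\chi$ with $\chi\in\ker\psi$,
and so lies in $\cM_{\theta_{n+1}}$.

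Let $N$ be the closure of $\bigcup N^{(n)}$, and put $\Gamma=\Pi/N$ and $E=E(N)$. Then
(i) is clear. Since $N\Pi_n=N^{(n)}\Pi_n$ for each $n$, (ii) follows from
\eqref{eq:layer}.

\smallskip\noindent\emph{The decomposition group.}
Choose a place of $E$ above $T=\xi$. Its residue field is a pro-$\ell$ extension of $L$,
and we claim that it is unramified at each $p\notin S\cup\{\ell\}$. This is the usual
specialization argument (compare \cite{DG}). The finite covers in our tower extend to
\'etale covers of $\mathbb P^1_{\mathcal O}\setminus\{r_1,\dots,r_m\}$, which settles the
case where $x$ is congruent to no $r_i$ modulo $p$. They are tamely ramified along
$X=r_i$, with index dividing $\ell$ because $g_i^\ell\in N$. By Abhyankar's lemma, they
are \'etale locally either trivial or given by adjoining $(X-r_i)^{1/\ell}$. The
remaining case thus follows from $\ell\mid\ord_p(x-r_i)$.

The decomposition group in $\Gamma\rtimes\Delta$ is consequently a quotient of $G$, and
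it maps onto $\Delta$. By the Schur--Zassenhaus theorem, after passing to a conjugate
place it has the form $H\rtimes\Delta$, where $H$ is the decomposition group in
$\Gamma$. The $\Delta$-module $H/H_2$ is a quotient of the Frattini quotient of $G_0$.
In the notation of Lemma~\ref{lem:GS}, this gives
\[
\eta_n\le\dim\Hom_\Delta(G_0,\F_\ell(n))=\dim H^1(G,\F_\ell(n)).
\]

We apply Lemma~\ref{lem:GS} to $\Gamma$, regarded as a quotient of $\cF$, with $d=20s$
and $t=1/(10s)$. The two conditions on the $\eta_n$ follow from Lemma~\ref{lem:coh}. By
Lemma~\ref{lem:action} and our construction, we may take
$\nu_n=m(s+4)^{n-1}+50\cdot2^nm$. Since $mt=5$,
\[
\sum_{n\ge2}\nu_nt^n=5\sum_{j\ge1}\Bigl(\frac{s+4}{10s}\Bigr)^j+\frac{1000\,t}{1-2t}
<\frac35.
\]
Hence $H$ has infinite index, which is (iii).
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:aux}

Write $h=h(x)=h(\xi)$; by Lemma~\ref{lem:lower}, $h\ge\ell^{1.97}$. Let $n$ be the least
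power of $\ell$ with $n\ge h^3$, so that $n\le h^4$. Every proper subgroup of a
pro-$\ell$ group lies in a normal subgroup of index $\ell$. Applying this repeatedly to
the decomposition group in Proposition~\ref{prop:tower}, we find a field $F\subset E$ of
degree $n$ over $L(T)$, obtained by successively adjoining $\ell$-th roots, which has a
place above $T=\xi$ with residue field $L$.

Let $z$ generate $F$ over $L(T)$ and be integral over $\Z[\zeta_\ell][T]$. Its
conjugates $z_1,\dots,z_n$ lie in $E$, and hence in $L[[T]]$. Let $z_0\in L[[T-\xi]]$ be
its expansion at the place just mentioned.

\subsection*{Radii of convergence}
Let $v$ be a place of $L$. If $v\nmid\ell$, then each of $z_0,\dots,z_n$ converges on the
largest open disc about its centre that contains no branch point. If $v\mid\ell$, the
same holds after dividing the radius by $n^2$. For infinite $v$ this is the monodromy
theorem. For finite $v$, apply Lemma~\ref{lem:kummer} on closed subdiscs to each
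$\ell$-th root in turn. The series $u^{1/\ell}$ converges on the same disc as $u$ if
$v\nmid\ell$, and on a disc smaller by a factor $\ell^2$ if $v\mid\ell$. The resulting
meromorphic function has no poles, since $z$ is integral.

Put $\varepsilon_v=[L_v:\Q_v]/[L:\Q]$, and
\[
\varrho_v=\begin{cases}
1/(2R)&\text{if }v\mid\infty,\\
\ell^{-1.7/m}&\text{if }v\mid\ell,\\
1&\text{otherwise.}
\end{cases}
\]
Then $z_1,\dots,z_n$ converge for $|T|_v<\varrho_v$; at $v\mid\ell$ this is
Proposition~\ref{prop:tower}(ii). For infinite $v$ they converge for
$|T|_v<2\varrho_v$. By \eqref{eq:sizes},
\begin{equation}\label{eq:rho}
\rho:=-\sum_v\varepsilon_v\log\varrho_v=\log(2R)+\frac{1.7\log\ell}{m}
\le\frac{1.9\log\ell}{m}.
\end{equation}

Call $v$ \emph{close} if $|\xi|_v<\varrho_v$. At a close place, the re-expansions of
$z_1,\dots,z_n$ about $\xi$ are the $n$ roots of the minimal polynomial of $z$. So there
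is an index $\gamma(v)\in\{1,\dots,n\}$ such that $z_0=z_{\gamma(v)}$ as functions on the
disc $|T-\xi|_v<\varrho_v$. For close $v$ we put $\varrho_v'=\varrho_v$. For other $v$
we put
\[
\varrho_v'=\min\bigl(1,|\xi-1/r_1|_v,\dots,|\xi-1/r_m|_v\bigr),
\]
divided by $n^2$ if $v\mid\ell$. Then $z_0$ converges for $|T-\xi|_v<\varrho'_v$ at every
$v$. Since $h(\xi-1/r_i)\le h+\log(2R)$, we have
\begin{equation}\label{eq:rhoprime}
0\le\rho':=-\sum_v\varepsilon_v\log\varrho_v'
\le m\bigl(h+\log(2R)\bigr)+\rho+2\log n\le(m+1)h-3.
\end{equation}
Finally, for close $v$ and for $1\le\gamma\le n$, put
\[
w_v=\varepsilon_v\log\frac{\varrho_v}{|\xi|_v},\qquad
W_\gamma=\sum_{\gamma(v)=\gamma}w_v.
\]
By the definition of the height,
\begin{equation}\label{eq:W}
h-\rho\le\sum_{v\text{ close}}w_v=\sum_\gamma W_\gamma\le h.
\end{equation}

\subsection*{An auxiliary function}

\begin{lem}\label{lem:aux}
We have $\sum_\gamma W_\gamma^2\le\rho(\rho'+3)+3h$.
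\end{lem}

\begin{proof}
Let $\kappa_v=\max(1,|\xi|_v)$ for finite $v$, and twice this for infinite $v$. Then
$|T|_v\le\kappa_v$ on both discs $|T|_v<\varrho_v$ and $|T-\xi|_v<\varrho'_v$, and
$\kappa:=\sum\varepsilon_v\log\kappa_v=h+\log2$. Let $M$ be a large integer and
$D=\lceil M/\kappa\rceil$. In this proof, constants may depend on everything except $M$.

As $z$ is integral, there are constants $e$ and $C_v$, with $C_v=1$ for finite $v$, such
that
\begin{equation}\label{eq:sup}
|T^iz_\gamma^j|_v\le C_v\kappa_v^{D+e}\qquad(0\le i<D,\quad0\le j<n,\quad0\le\gamma\le n)
\end{equation}
on the disc attached to $z_\gamma$. We seek a non-zero function
\[
\Phi=\sum_{0\le i<D}\ \sum_{0\le j<n}c_{ij}T^iz^j\in F,\qquad c_{ij}\in L,
\]
such that $\Phi_0$ vanishes to order at least $M$ at $\xi$. Here $\Phi_\gamma$ denotes
the series obtained by substituting $z_\gamma$ for $z$. This imposes $M$ linear
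equations. By \eqref{eq:sup} and Cauchy's inequality, each has projective height at most
\[
D\kappa+M\rho'+O(1)=M(\rho'+1)+O(1).
\]
The number of unknowns is $nD\ge M(\rho'+2)$, since $n\ge h^3\ge\kappa(\rho'+2)$.

Siegel's lemma \cite[\S2.9]{BG} states that $M$ linear equations over $L$ in $M'>M$
unknowns, each of height at most $\eta$, have a non-zero solution of height at most
$M(\eta+\log M')/(M'-M)+O_L(1)$. We thus obtain a non-zero vector $(c_{ij})$ of height
at most $M+O(\log M)$. As $z$ has degree $n$, we have $\Phi\ne0$, and so every
$\Phi_\gamma$ is non-zero. By \eqref{eq:sup}, the $\Phi_\gamma$ are bounded on their
$v$-adic discs by numbers $K_v$ with
\[
\sum_v\varepsilon_v\log K_v\le M+D\kappa+O(\log M)\le3M,
\]
once $M$ is large enough.

Let $\mu_\gamma$ be the order of vanishing of $\Phi_\gamma$ at its centre, and let
$\alpha_\gamma\in L^\times$ be its leading coefficient. Thus $\mu_0\ge M$. At every place,
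Cauchy's inequality gives
\[
|\alpha_0|_v\le K_v(\varrho_v')^{-\mu_0},\qquad
|\alpha_\gamma|_v\le K_v\varrho_v^{-\mu_\gamma}\quad(1\le\gamma\le n).
\]
If $v$ is close and $\gamma=\gamma(v)$, then $\Phi_0$ and $\Phi_\gamma$ represent the same
function, which vanishes to order $\mu_0$ at $\xi$ and to order $\mu_\gamma$ at $0$.
Jensen's formula, or its non-archimedean analogue, then gives the stronger bounds
\[
|\alpha_0|_v\le K_v(\varrho_v')^{-\mu_0}\Bigl(\frac{|\xi|_v}{\varrho_v}\Bigr)^{\mu_\gamma},
\qquad
|\alpha_\gamma|_v\le K_v\varrho_v^{-\mu_\gamma}\Bigl(\frac{|\xi|_v}{\varrho_v}\Bigr)^{\mu_0}.
\]
Applying the product formula to $\alpha_0$ and to each $\alpha_\gamma$, we obtain
\[
\sum_{\gamma=1}^n\mu_\gamma W_\gamma\le(\rho'+3)\mu_0,\qquad\qquad
\mu_0W_\gamma\le\rho\mu_\gamma+3\mu_0\quad(1\le\gamma\le n).
\]
Multiply the second inequality by $W_\gamma$ and sum over $\gamma$. The first inequality
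and \eqref{eq:W} now give the lemma, on dividing by $\mu_0$.
\end{proof}

\subsection*{The contradiction}
From Lemma~\ref{lem:aux}, \eqref{eq:rho} and \eqref{eq:rhoprime},
\begin{equation}\label{eq:upper}
\sum_{v\text{ close}}w_v^2\le\sum_\gamma W_\gamma^2\le(m+1)\rho h+3h<1.91\,h\log\ell.
\end{equation}
On the other hand, let $v$ be a close place above a prime $p\notin S\cup\{\ell\}$, and
let $f_p$ be the order of $p$ modulo $\ell$. Then $\varepsilon_v=f_p/(\ell-1)$, and
$\ord_p(\xi)=-\ord_p(x-r_1)$ is a positive multiple of $\ell$. Therefore
\[
w_v\ge\log(p^{f_p}).
\]
As $p^{f_p}\equiv1\pmod\ell$, at most $\ell^{0.95}$ primes $p$ have
$p^{f_p}<\ell^{1.95}$. The close places with $w_v<1.95\log\ell$ thus lie above at most
$\ell^{0.95}+s+2$ places of $\Q$, and so contribute at most $4\ell^{1.95}\log\ell$ to the
sum in \eqref{eq:W}. Since $h\ge\ell^{1.97}$, the other close places contribute at least
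$0.99h$. Hence
\[
\sum_{v\text{ close}}w_v^2\ge1.95\cdot0.99\,h\log\ell>1.93\,h\log\ell.
\]
This contradicts \eqref{eq:upper}, and proves Theorem~\ref{thm:general}. \qed

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:ST}}

We begin with Theorem~\ref{thm:main}. By Rosser and Schoenfeld \cite{RS}, for $k\ge17$,
\[
\frac{k}{\log k}\le\pi(k)\le\frac{k}{\log k-3/2}.
\]
The hypothesis $50\pi(k)\le k$ thus gives $\log k\ge50$, and then
$250\pi(k)\log(2k)<300k$.

Suppose that \eqref{eq:main} holds with $y\ne0$, $\ell$ prime and $\log\ell\ge300k$. Let
$S$ be the set of primes up to $k$, and let $p\notin S$. If $\ord_p(x)<0$, then all the
factors $x+i$ have the same valuation at $p$, and $\ell\nmid\#\cA$. If $\ord_p(x)\ge0$,
then at most one of them has non-zero valuation. In either case
$\ell\mid\ord_p(x+i)$ for all $i\in\cA$.

We apply Theorem~\ref{thm:general} to the number $x+k$ and the integers $k-i$ with
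$i\in\cA$, taking $R=k$. It shows that each $x+i$ is an $S$-unit. By
Lemma~\ref{lem:erdos} we have $h(x+k)\le2k$, whence $\ell\,h(y)\le3k^2$ and so
$y=\pm1$. But the product in \eqref{eq:main} is never $\pm1$: this would make $x$ an
integer, and a product of three or more distinct integers is not $\pm1$. The bound on
$\ell$ is proved.

For each of the finitely many remaining primes $\ell$, the curve \eqref{eq:main} has
genus at least $2$. By Faltings' theorem \cite{Fal}, the product is therefore a non-zero
perfect power for only finitely many $x\in\Q$. As it is not $\pm1$, each such $x$ occurs
with only finitely many pairs $(y,\ell)$. This completes the proof of
Theorem~\ref{thm:main}.

For Corollary~\ref{cor:ST}, let $S$ be the set of primes dividing $2a\Disc(f)$, and let
$\beta_1,\dots,\beta_m$ be the rational roots of $f$. Choose $c\in\Z$ so that the
integers $r_i=a\beta_i+c$ are positive. Their differences are $S$-units. Let
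$f(x)=y^\ell\ne0$ with $\ell>\deg f$ prime, and let $p\notin S$. If $\ord_p(x-\beta_i)$
is positive, then it equals $\ord_p f(x)$; if it is negative, then it equals
$\ord_pf(x)/\deg f$. So it is always divisible by $\ell$. If also
$\log\ell\ge250s\log(2\max r_i)$, then Theorem~\ref{thm:general} and
Lemma~\ref{lem:erdos} bound $h(ax+c)$ explicitly. This bounds $\ell\,h(y)$, and hence
bounds $\ell$ when $y\ne\pm1$. Finiteness follows as before. \qed

\section{Concluding remarks}

Theorem~\ref{thm:general} also applies to progressions with arbitrary common
difference, as studied in \cite{BS2,Pr2,Xu}. Suppose that $\#\cA>50\pi(k)$ and
\[
\prod_{i\in\cA}(n+id)=by^\ell\ne0
\]
in integers, where $d\ge1$, $\gcd(n,d)=1$, $\ell$ is prime and no prime factor of $b$
exceeds $k$. Then either $\log\ell<6k^2$, or no factor $n+id$ has a prime divisor
exceeding $k$. To see this, let $S$ be the set of primes up to $k$, fix $j\in\cA$, and put
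$\Lambda=\lcm(1,\dots,k)$, so that $\log\Lambda<1.04k$ by \cite{RS}. For
$i\in\cA\setminus\{j\}$ we have
\[
\frac{\Lambda d}{n+jd}-\frac{\Lambda}{j-i}=\frac{\Lambda}{i-j}\cdot\frac{n+id}{n+jd}.
\]
Apply Theorem~\ref{thm:general} to $\Lambda d/(n+jd)$ and the integers $\Lambda/(j-i)$,
all translated by $\Lambda+1$, with $R=2\Lambda+1$. If $\log\ell\ge6k^2$, it shows that
each ratio $(n+id)/(n+jd)$ is an $S$-unit. This suffices, as no two terms share a prime
factor exceeding $k$.

We have not proved the conjecture of the introduction in general, nor Sander's
conjecture for the finitely many $k$ left open by \cite{Xu}. The constant $50$ could be
lowered, but our method needs at least $\pi(k)$ factors. With fewer, the numbers $x+i$
may be multiplicatively independent modulo $\ell$-th powers, apart from the relation
\eqref{eq:main}, and the tower then has no first layer.

\end{document}
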